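\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{dfn}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\II}{\mathrm{II}}
\newcommand{\n}{\mathbf n}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Existence of Alexandrov-Nirenberg Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Alexandrov-Nirenberg metric admits an isometric embedding in $\R^3$ which is smooth up to the boundary. Either all boundary curves can be placed in tangent planes, or the metric has infinitely many noncongruent smooth embeddings.
\end{abstract}
\maketitle

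\section{Introduction}

A basic question in differential geometry is which metrics on a compact surface are induced by an embedding in $\R^3$. For metrics of positive Gauss curvature $K$ on $\mathbb S^2$, this is the Weyl problem, solved by Nirenberg \cite{N1} and Pogorelov \cite{P}. Guan and Li \cite{GL}, and Hong and Zuily \cite{HZ}, obtained $C^{1,1}$ embeddings when $K\ge0$.

For surfaces with boundary, positive curvature is not enough. Gromov and Rokhlin \cite{GR} gave a positively curved disc with no $C^2$ isometric immersion. If the geodesic curvature $k_g$ of the boundary is positive, the disc embeds as a convex cap \cite{P}. Hong \cite{Ho} studied the smoothness of such caps up to the boundary, allowing $K$ to vanish there. Refer to \cite{HH} for an account.

Boundaries with $k_g<0$ arise from closed surfaces with curvature of mixed sign. A closed surface in $\R^3$ is {\it tight} if its total positive curvature has the least possible value $4\pi$. The rigidity of tight surfaces was studied by Alexandrov \cite{A} and Nirenberg \cite{N2}, and smooth nonrigid examples were found recently by Ghomi, Qiu, Raffaelli and Zhang \cite{GQRZ}. On the side of existence, Han and Lin \cite{HL} found obstructions on the torus. Thin strips along a closed curve on which $K$ changes sign were embedded by Cao \cite{Cao}, under additional conditions.

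Suppose that $\nabla K\ne0$ wherever $K=0$ on a tight surface. Then the region $D$ of positive curvature satisfies
\begin{equation}\label{AN}
K>0\ \text{ in }D,\qquad K=0\ \text{ and }\ \nabla K\ne0\ \text{ on }\partial D,\qquad \int_DK\,dA=4\pi .
\end{equation}
Moreover, each boundary curve is a convex curve in a tangent plane and has $k_g<0$. Han, Hong and Huang \cite{HHH} called a surface in $\R^3$ satisfying \eqref{AN} an {\it Alexandrov-Nirenberg surface}. They proved a compactness theorem as a step toward their stated goal, the existence of the corresponding isometric embeddings. The intrinsic conditions in this problem are the following.

\begin{dfn}
A smooth metric $g$ on a compact connected surface $\bar D$, with boundary curves $\sigma_1,\dots,\sigma_J$, is an {\it Alexandrov-Nirenberg metric} if \eqref{AN} holds, $k_g<0$ on $\partial D$, and each $\sigma_j$ has the same length and the same curvature function $-k_g$ as the boundary of a smooth plane convex domain $F_j$.
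\end{dfn}

Our main result solves the existence problem for all such metrics.

\begin{theorem}\label{main}
Every Alexandrov-Nirenberg metric on $\bar D$ is induced by a $C^\infty$ embedding of $\bar D$ in $\R^3$.
\end{theorem}

We can also describe the embeddings. By the Gauss-Bonnet theorem, gluing the domains $F_j$ to $\bar D$ yields a sphere $(S,\hat g)$ of nonnegative curvature. It has a convex isometric embedding $X_0$ of class $C^{1,1}$, unique up to congruence. We call $X_0(F_j)$ a {\it face}. A face is intrinsically flat, but it need not lie in a plane.

\begin{theorem}\label{dich}
Let $g$ be an Alexandrov-Nirenberg metric.

$\operatorname{(1)}$ If all faces are planar, then $X_0$ is $C^\infty$ on $\bar D$.

$\operatorname{(2)}$ If some face is not planar, then $X_0|_{\bar D}$ is a uniform limit of $C^\infty$ isometric embeddings of $\bar D$ whose normal curvature along $\partial D$ vanishes nowhere. Infinitely many of these embeddings are mutually noncongruent.
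\end{theorem}

Both cases occur; see Remark \ref{example}. An embedding with all boundary curves in tangent planes can be capped off to a closed convex surface, and so is congruent to $X_0$. Hence such an embedding exists precisely in case (1), and the embeddings in case (2) are not positive parts of tight surfaces. Case (2) also shows that the planarity and the rigidity asserted in \cite[Theorem A]{HHH} do not follow from \eqref{AN} alone. They need the setting of \cite{A,N2}, where $D$ is part of a closed tight surface. The compactness theorem of \cite{HHH} should be read with this hypothesis, or with planarity assumed.

The main difficulty is that \eqref{AN} leaves no room among convex surfaces: the whole curvature $4\pi$ is used by $D$, and $X_0$ is rigid. The boundary of a bent face has points at which the degenerate equation is characteristic, and no perturbation within convex surfaces can remove them. We proceed in three steps.

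Step 1. Near a bent face, put the origin at the barycenter of the face. This point is {\it inside} the convex body. A positive source on the face, added to the Darboux equation, makes the solution strictly convex there. The source creates a holonomy, whose first order term vanishes by the choice of origin.

Step 2. Use this solution as a subsolution of a Dirichlet problem near $\sigma_j$. Cancel the remaining holonomy, and match the result with a closed convex surface, by a fixed point argument.

Step 3. Prove regularity up to the boundary in the non-characteristic and the characteristic cases. A unique continuation theorem in the latter case handles metrics having faces of both kinds.

Step 1 is a smooth analogue of the generalized convex polytopes of Bobenko and Izmestiev \cite{BI}, which have curvature along rays from a point. The use of subsolutions follows Guan and Spruck \cite{GS}. In the non-characteristic case we start from the Schauder estimates of Le and Savin \cite{LS}, and then use an intrinsic form of the partial Legendre transform; compare \cite{HHW}. In the characteristic case, the ideas of studying the double normal component of the second fundamental form and of raising the dimension come from \cite{HHH}. The a priori estimates there assume smoothness up to the boundary, which we have to prove.

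Section \ref{sec-convex} concerns the convex surface $X_0$, and Section \ref{sec-darboux} the Darboux equation. Sections \ref{sec-nonchar} and \ref{sec-char} contain the two regularity theorems. Section \ref{sec-replace} gives the construction near one bent face, and Section \ref{sec-proof} completes the proofs.

\section{Convex Realizations}\label{sec-convex}

In this section, we fix the notation and construct $X_0$.

Let $\sigma=\sigma_j$ and $F=F_j$. In geodesic coordinates on both sides of $\sigma$,
$$\hat g=B^2ds^2+dt^2\quad\text{for }|t|\le t_*,\qquad B=1+\kappa t\quad\text{for }t\le0,$$
where $t>0$ in $D$ and $\kappa=-k_g>0$. These coordinates define the smooth structure of $S$, and $\hat g$ is $C^{2,1}$. We take $t_*$ small, so that the strips are disjoint, $k=B_t/B>0$, and $K$ is comparable to $t$ for $t\ge0$. The notation $\{t\le t_0\}$ stands for a disc which includes all of $F$.

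Set $e_1=B^{-1}\partial_s$ and $e_2=\partial_t$. The components of $\nabla^2v$ in this frame are
\begin{equation}\label{hess}
e_1e_1v+kv_t,\qquad e_1v_t-ke_1v,\qquad v_{tt}.
\end{equation}
For an immersion $X$ with $K>0$ we choose the normal $\n$ so that $\nabla^2X=-\II\,\n$ with $\II>0$. The components $L,M,N$ of $\II$ in the frame $e_1,e_2$ satisfy
\begin{equation}\label{GC}
L_t-e_1M=k(N-L),\qquad M_t-e_1N=-2kM,\qquad LN-M^2=K .
\end{equation}

We fix a smooth function $w$ on $\{t\le t_*\}$ which depends only on $t$ for $t\ge0$ and satisfies $\nabla^2w\ge2\hat g$. To get one, take a convex function of $t$ which is constant for $t\le-t_*/2$ and has positive first and second derivatives for $t>-t_*/2$. Then add a small multiple of $|x|^2$, cut off in $-t_*/4\le t<0$, and multiply by a large constant.

We use the following known results.

(W) A smooth metric with $K>0$ on $\mathbb S^2$ has a smooth convex isometric embedding \cite{N1,P}. Isometric closed convex surfaces are congruent \cite{P}.

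(G) Let $X$ be a smooth immersion with $K>0$, $|X|\le R$ and mean curvature $H$. At an interior maximum of $He^{|X|^2/(8R^2)}$, the value of $H$ is bounded in terms of $R$ and upper bounds of $K$ and $-\Delta K$. See the proof of \cite[Lemma 2.6]{HHH}, and \cite{GL,HZ}.

(H) For an immersion with $K>0$, all derivatives of $\II$ are bounded in the interior in terms of the metric, a positive lower bound of $K$, and $\int H\,dA$. This is the estimate of Heinz \cite{He}, followed by the Schauder theory; see also \cite[Chapter 9]{HH}.

(J) Let $\bar\Omega$ be a compact connected surface with smooth boundary and $\omega:\bar\Omega\to\mathbb S^2$ a $C^1$ embedding. Let $\omega_i:\bar\Omega\to\mathbb S^2$ be $C^1$ maps with the same orientation, whose induced metrics converge uniformly to that of $\omega$. Then $\omega_i$ is injective for large $i$, and $\omega_i\to\omega$ uniformly after rotations. This follows, by a covering, from John's theorem \cite{J,MS}: a locally $(1+\eps)$-bi-Lipschitz map of a disc or half disc into the plane is bi-Lipschitz, with a constant tending to $1$ as $\eps\to0$.

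\begin{lemma}\label{smooth}
There is a constant $C_0$ such that, for any $t_0\in(0,t_*)$, there are smooth metrics $\gamma$ on $\{t\le t_*\}$, arbitrarily $C^2$-close to $\hat g$, with $K>0$, $\Delta K\ge-C_0$, and $\gamma=g$ for $t\ge t_0/8$.
\end{lemma}

\begin{proof}
Write $B=1+\kappa t+t_+^3B_1$, where $B_1$ is smooth and $B_1(s,0)<0$. Replace $t_+^3$ by its mollification $\varrho(t)$ of radius $\eps$. The new curvature is $-(\varrho B_1)_{tt}/B$. Since $\varrho''$ is nondecreasing, we have $0\le\varrho'\le(t+\eps)_+\varrho''$ and $0\le\varrho\le(t+\eps)^2\varrho''$. So the curvature is nonnegative, and positive for $t>0$, if $t_*$ is small. Since $\varrho'''$ is bounded and $\varrho''''\ge0$, we have $\Delta K=-\varrho''''B_1/B+O(1)\ge-C$. In $t_0/16\le t\le t_0/8$, where $\varrho\to t^3$ smoothly, return to $t^3$ by a cutoff function. Last, multiply the metric by $e^{-2\eps'w}$, with $w$ cut off in the same strip and $\eps'\ll\eps$. This makes $K>0$ everywhere.
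\end{proof}

We call such a $\gamma$ a {\it smoothing}. Enlarge $C_0$ so that $\Delta K\ge-C_0$ for $g$ on $\bar D$. Consider the smooth metrics on $S$, in a fixed small $C^2$-neighborhood of $\hat g$, with $K>0$ and $\Delta K\ge-C_0-1$. We call their convex embeddings {\it approximating surfaces}. By (G), they satisfy a uniform bound $|\II|\le C_1$. In particular they enclose balls of radius $1/C_1$, and their intrinsic and extrinsic distances are uniformly comparable. By (W), when the metrics tend to $\hat g$, these surfaces converge in $C^1$, after rigid motions, to a convex $C^{1,1}$ embedding $X_0$ of $(S,\hat g)$. By (H), $X_0$ is smooth in $D$.

\begin{lemma}\label{chord}
For no $j$ is $X_0|_{\bar D}$ of class $C^2$ up to $\sigma_j$ with $L>0$ on all of $\sigma_j$.
\end{lemma}

\begin{proof}
Suppose the contrary for $\sigma=\sigma_j$. Then the Gauss map $\n$ is an immersion on $\sigma$.

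The tangent plane at a point of $D$ touches the surface only at that point. Thus $\n(D)$ has area $4\pi$ and is disjoint from $\n(F)$. An extreme point of the convex body has arbitrarily small caps around it, and each cap has a spherical image of positive area. Hence no interior point of $F$ is extreme. So, for $x$ in the interior of $F$, the contact set $G(x)$ of the tangent plane at $x$ is a convex subset of $F$ whose extreme points lie on $\sigma$.

The set of pairs of distinct points $a,a'\in\sigma$ with $\n(a)=\n(a')$ is therefore nonempty, and it is compact. Choose a pair bounding an arc $I$ of least length. The chord $aa'$ of $F$ lies in a contact set. Take $x$ strictly between $I$ and this chord. Then $G(x)$ has an extreme point $c$ in the interior of $I$, and another one $c'$. If $c'\in I$, the pair $c,c'$ bounds a shorter arc. Otherwise the chords $cc'$ and $aa'$ cross, so $\n(c)=\n(a)$, and the pair $a,c$ bounds a shorter arc. This is a contradiction.
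\end{proof}

\begin{remark}\label{example}
The outer half of a torus of revolution gives case (1) of Theorem \ref{dich}. For case (2), start from the graph $z=x^2/2+\phi(x^2+y^2)$, where $\phi$ is smooth, convex, nonnegative and vanishes exactly on a short interval $[0,c]$. Complete it to a smooth closed convex surface with $K>0$ outside the flat piece $F$. This piece is intrinsically a uniformly convex disc, and is not planar. Let $g_0$ be the metric. Solve $-\Delta\psi=f_1-f_2$, where $f_1\ge0$ vanishes on $F$, is smooth elsewhere and equals $\operatorname{dist}(\cdot,F)$ near $F$, and $f_2$ is smooth, supported away from $F$, with the same integral. For small $\eps>0$, $e^{2\eps\psi}g_0$ is an Alexandrov-Nirenberg metric on the closure of the complement of $F$. By (W), its convex realization tends to the original surface as $\eps\to0$. So its face is not planar.
\end{remark}

\section{Darboux Equations near Boundary}\label{sec-darboux}

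In this section, we study a Dirichlet problem for the Darboux equation with a source term.

For a metric $\gamma$ and a function $u$, set
$$A(u)=\gamma+\nabla^2u,\qquad p=\sqrt{-2u-|\nabla u|^2}.$$
We call $u$ {\it admissible} if $A(u)>0$. Let $X$ be an isometric immersion and $O$ a point with $\langle X-O,\n\rangle>0$. Its {\it Darboux function} $u=-|X-O|^2/2$ satisfies
\begin{equation}\label{Darboux}
p=\langle X-O,\n\rangle,\qquad A(u)=p\,\II,\qquad \det A(u)=Kp^2 .
\end{equation}
Since $2pH=2+\Delta u$, the estimate (H) applies whenever $|\nabla u|$ and $1/p$ are bounded. The radial projection $(X-O)/|X-O|$ induces the metric $(\gamma-d\rho^2)/\rho^2$, with $\rho=\sqrt{-2u}$.

Conversely, let $u$ be any function on a surface $\Omega$ with $p>0$, and put $\II=A(u)/p$. Define a metric connection on $E=T\Omega\oplus\R\n$ by
$$\mathcal D_ve=\nabla_ve-\II(v,e)\n,\qquad \mathcal D_v\n=\II(v,\cdot)^\sharp .$$
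The section $\xi=-\nabla u+p\n$ satisfies $\mathcal D_v\xi=v$. Since $\II$ is symmetric, the curvature of $\mathcal D$ annihilates $\xi$. It is thus an infinitesimal rotation about $\xi$, and the usual computation of the Gauss equation gives its $\n$-component. Up to a sign fixed by the orientation, the curvature is
\begin{equation}\label{curv}
\frac{\det A(u)-Kp^2}{p^3}\,(\xi\times\cdot)\,dA .
\end{equation}
If $\det A(u)=Kp^2$, the connection is flat. Then $\xi$, written in a parallel frame, is an isometric immersion of the universal cover with Darboux function $u$. It is single valued if the holonomy is trivial.

We now work near one curve $\sigma$. Fix a smooth function $m$ on $S$, positive in the interior of $F$ and zero elsewhere, with $\int_Fm\,dA=1$. Let $b>0$, and let $d$ bound the diameters of the approximating surfaces. Fix a smooth positive function $P=P(u,|\nabla u|^2)$, constant outside a compact set, with $P=p$ when $|u|\le d^2$ and $b/4\le p\le2d$. For $t_0<t_*/2$ and $0<\tau<t_0/8$, set
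$$U=\{t\le t_0\},\qquad \Gamma=\partial U,\qquad U_\tau=\{\tau\le t\le t_0\}.$$
Subtract a constant from $w$ so that $w=0$ on $\Gamma$. Then $w\le0$ in $U$.

Let $\Omega$ be $U$ or $U_\tau$, with a smooth metric $\gamma$ of positive curvature which equals $g$ near $\partial\Omega$. For $\delta\ge0$, consider
\begin{equation}\label{eq}
\det A(u)=f[u]\equiv KP^2+\delta mP^3\quad\text{in }\Omega .
\end{equation}
The Lipschitz constant $\theta$ of $\sqrt f$ in $(u,\nabla u)$ is at most $C(b)(\sup K+\delta)^{1/2}$. We always take $t_0$, $\delta$ and $\|\gamma-\hat g\|_{C^2}$ so small, depending on $b$, that
\begin{equation}\label{small}
\nabla^2w\ge\gamma,\qquad \theta\sup_U\big(|w-1|+|\nabla w|\big)\le\frac1{10}.
\end{equation}
We call a smooth function $v$ an {\it $\eps$-approximate solution} if there is a symmetric tensor $A'\ge0$ with
$$|A(v)-A'|\le\frac\eps{10},\qquad \big|\sqrt{\det A'}-\sqrt{f[v]}\big|\le\frac\eps{10}.$$

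\begin{lemma}\label{dirichlet}
Let $v$ be an $\eps$-approximate solution, and set $\underline u=v+\eps w$, $\bar u=v-\eps w$.

$\operatorname{(1)}$ If $u$ is an admissible solution of \eqref{eq} and $\underline u\le u\le\bar u$ on $\partial\Omega$, then $\underline u\le u\le\bar u$ in $\Omega$. In particular, an admissible solution is determined by its boundary values.

$\operatorname{(2)}$ If $A(\bar u)(e_1,e_1)>0$ on $\Gamma$, there is a smooth admissible solution with $u=\underline u$ on $\partial\Omega$. It satisfies
\begin{equation}\label{tang}
A(u)(e_1,e_1)\ge A(\bar u)(e_1,e_1)\ \text{ on }\Gamma,\qquad
A(u)(e_1,e_1)\ge\frac\eps2\ \text{ on }\partial\Omega\setminus\Gamma .
\end{equation}
For any function $v_0$, with $C$ depending only on $\sup|\nabla^2v_0|$,
\begin{equation}\label{grad}
\sup_\Omega|\nabla(u-v_0)|\le2\sup_{\partial\Omega}|\nabla(\underline u-v_0)|+C\sup_\Omega|u-v_0|^{1/2}.
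\end{equation}
\end{lemma}

\begin{proof}
We use $\sqrt{\det(A+a\gamma)}\ge\sqrt{\det A}+a$ for $A\ge0$ and $a\ge0$. With \eqref{small}, it gives $A(\underline u)\ge\eps\gamma/2$ and $\det A(\underline u)\ge f[\underline u]$. It also gives $\det A(\bar u)\le f[\bar u]$ wherever $A(\bar u)>0$.

Suppose $a=\max(\underline u-u)/(1-w)>0$. Then $\underline u+a(w-1)$ touches $u$ from below at an interior point. There,
$$\sqrt{\det A(u)}\ge\sqrt{f[\underline u]}+a>\sqrt{f[u]},$$
which is absurd. The same argument, with $u+a(w-1)$ touching $\bar u$, gives $u\le\bar u$. This proves (1).

Now let $u=\underline u$ on $\partial\Omega$. By (1), $u_t\ge\bar u_t$ on $\Gamma$ and $u_t\ge\underline u_t$ on $\{t=\tau\}$. Since $k>0$, \eqref{hess} yields \eqref{tang}. Next, let $a=|\nabla(u-v_0)|$ at some point, and follow the geodesic in the direction of this gradient. Since $\nabla^2(u-v_0)\ge-C\gamma$, the derivative of $u-v_0$ stays at least $a/2$ for a length $a/(2C)$. If the geodesic reaches $\partial\Omega$ earlier, the derivative of $u$ there is at most that of $\underline u$. Otherwise $u-v_0$ increases by at least $a^2/(4C)$. This proves \eqref{grad}.

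For the existence, use the method of continuity with right-hand sides $(1-a)\det A(\underline u)+af$, $0\le a\le1$. Their square roots satisfy \eqref{small}, and $\underline u$, $\bar u$ remain barriers. So all the above estimates hold along the path. The linearized operator is invertible, since $w-1$ is a negative strict subsolution of it. The equations are nondegenerate, and the second derivative estimates are the standard ones for the Dirichlet problem with a subsolution \cite{GS,JTY}. Namely, Pogorelov's computation with the auxiliary function $|\nabla u|^2+Cw$ reduces them to the boundary. The mixed derivatives are bounded there by the barrier of \cite{GS}, since $u\ge\underline u$ and $A(\underline u)>0$. The double normal derivative is then bounded by the equation and \eqref{tang}. The Evans-Krylov and Schauder estimates finish the proof.
\end{proof}

By these estimates and the uniqueness, $u$ depends continuously on the data in $C^\infty$.

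\section{Regularity near Non-characteristic Boundary}\label{sec-nonchar}

In this section, we treat a boundary curve with positive normal curvature.

\begin{theorem}\label{nonchar}
Let $Y$ be a $C^{1,1}$ isometric immersion of $\{0\le t\le t_0\}$ which is smooth for $t>0$. Suppose it has a Darboux function $u$ with $p>0$, such that $u(\cdot,0)$ is smooth and $1+u_{ss}+\kappa u_t>0$ on $\sigma$. Then $Y$ is smooth up to $\sigma$, and $L>0$ on $\sigma$.
\end{theorem}

\begin{proof}
{\it Step 1. H\"older continuity of $\II$.} We identify $e_i$ with $dY(e_i)$. Letting $t\to0$ in the structure equations, we find that $c=Y(\cdot,0)$ satisfies $c''=-\kappa e_2-L_0\n$ for a bounded function $L_0$. Differentiating $u=-|c-O|^2/2$ twice gives
\begin{equation}\label{bc}
L_0=(1+u_{ss}+\kappa u_t)/p .
\end{equation}
Hence $L_0$ is positive and Lipschitz, and $c$ is $C^{2,1}$.

At a given point of $\sigma$, set $e=-\n-a_0e_2$ with $a_0>\kappa/L_0$. Then $c''=L_0e+(a_0L_0-\kappa)e_2$ there. So, with $e$ as the vertical direction, the surface is locally the graph of a convex $C^{1,1}$ function $z$ over a {\it convex} domain. The boundary of the domain and the boundary values of $z$ are $C^{2,1}$ near the point. These values separate quadratically from the tangent plane, since $L_0>0$. Moreover,
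$$\det D^2z=K(1+|Dz|^2)^2=G\cdot\operatorname{dist}(\cdot,\text{boundary}),$$
where $G$ is positive and Lipschitz, because $K$ is $C^{1,1}$ in the projected coordinates. Under these hypotheses, the theorem of Le and Savin \cite[Theorem 1.2]{LS} states that $z\in C^{2,1/2}$ up to the boundary near the point. Thus $L,M,N\in C^{1/2}$ up to $\sigma$, and $L$ has a positive lower bound near $\sigma$.

{\it Step 2. Lagrangian coordinates.} Set
$$a=1/L,\quad \mu=M/L,\quad q=\mu^2+Ka^2,\qquad Z=e_2-\mu e_1,\quad T=ae_1 .$$
Since $N=q/a$, the equations \eqref{GC} become
$$Za=-T\mu-ka(q-1),\qquad Z\mu=T(Ka)-k\mu(q+1).$$
The first of these and $[e_2,e_1]=-ke_1$ give $[Z,T]=-kqT$.

Let $t_1>0$ be small and $\phi(s)=K_t(s,0)^{-1/2}$. Choose a coordinate $y$ on the circle $t=t_1$ with $T=\phi\,\partial_y$, and extend it to be constant along $Z$. In the coordinates $(y,t)$ on $0<t\le t_1$, we have
$$Z=\partial_t,\qquad T=\Lambda\partial_y,\qquad \Lambda_t=-kq\Lambda,\qquad \Lambda=\phi(s)\big(1+O(t_1)\big).$$
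Hence $\mu=-Bs_t$, $a=\Lambda Bs_y$, and $(\mu/\Lambda)_t=(Ka)_y-k\mu/\Lambda$. Define $x=x(s)$ by $dx=ds/\phi$. Then
\begin{equation}\label{grushin}
(c_1x_t)_t+(tc_2x_y)_y=-kc_1x_t,\qquad c_1=\frac{B\phi}\Lambda,\quad c_2=\frac{K\Lambda B\phi}{t}.
\end{equation}
The $c_i$ are smooth functions of $(t,x,\Lambda)$, and $c_i=1+O(t_1)$. Also, $\nabla^2u=p\,\II-g$ gives
$$Zu=e_2u-\mu e_1u,\qquad Z(e_1u)=\mu(1+ke_2u),\qquad Z(e_2u)=pKa-1-k\mu e_1u .$$
Let $V=(x-c_0y,\Lambda,u,e_1u,e_2u)$, where the constant $c_0$ makes $V$ periodic in $y$. The above equations and \eqref{bc} have the form
\begin{equation}\label{ode}
V_t=G_1(t,y,V,x_t)+t\,G_2(t,y,V,x_y),\qquad x_y=G_3(y,V)\ \text{ on }t=0,
\end{equation}
with smooth $G_i$. By Step 1, $V$, $x_t$ and $x_y$ are $C^{1/2}$ up to $t=0$, with sup norms bounded independently of $t_1$. All functions are smooth on $t=t_1$.

{\it Step 3. Higher derivatives.} Fix $\nu\ge3$. For $0<\eps<1$ and a periodic function $v(y)$, set
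$$|v|_\eps^2=\sum_\zeta\langle\zeta\rangle^{2\nu}\langle\eps\zeta\rangle^{1/2-2\nu}|\hat v(\zeta)|^2 .$$
This norm is finite for $v\in C^{1/2}$, and increases to the $H^\nu$-norm as $\eps\to0$. For smooth $G$, we have, uniformly in $\eps$,
$$|G(v)|_\eps\le C(\sup|v|)(1+|v|_\eps),\qquad |vv'|_\eps\le C\big(|v|_\eps\sup|v'|+|v'|_\eps\sup|v|\big).$$
Indeed, the Littlewood-Paley proof of these inequalities \cite{Me} uses only that the ratios of consecutive dyadic weights lie in a fixed compact subset of $(1,\infty)$.

Below, $C$ is independent of $t_1$ and $\eps$, while $C'$ is independent of $\eps$. Set
$$\mathcal E^2=\int_0^{t_1}\big(|x_t|_\eps^2+t|x_y|_\eps^2\big)\,dt<\infty .$$
By \eqref{ode} and the Gronwall inequality,
\begin{equation}\label{Vest}
\sup_t|V|_\eps+|x_y(\cdot,0)|_\eps\le C'+C\sqrt{t_1}\,\mathcal E .
\end{equation}
Write \eqref{grushin} as $x_{tt}+tx_{yy}=(E_1)_t+(tE_2)_y+E_3$, with $E_1=(1-c_1)x_t$, $E_2=(1-c_2)x_y$ and $E_3=-kc_1x_t$. Let $\|\cdot\|$ be the $L^2(0,t_1)$-norm of $|\cdot|_\eps$. The product inequality and \eqref{Vest} give
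$$\|E_1\|+\|\sqrt t\,E_2\|+t_1\|E_3\|\le C'+Ct_1\mathcal E .$$
Test each Fourier mode of the equation with
$$\hat x(\zeta,t)-\hat x(\zeta,0)(1-t/t_\zeta)_+-\hat x(\zeta,t_1)\,t/t_1,\qquad t_\zeta=\min\{t_1,\langle\zeta\rangle^{-2/3}\},$$
and use the Poincar\'e inequality for $E_3$. The second term has energy at most $C(t_1^{-1}+\langle\zeta\rangle^{2/3})|\hat x(\zeta,0)|^2$. This is at most $C\zeta^2|\hat x(\zeta,0)|^2$ for $|\zeta|\ge t_1^{-1/2}$. The lower frequencies and the third term contribute at most $C'$. Summing over $\zeta$, we get
$$\mathcal E\le C'+C\big(\|E_1\|+\|\sqrt t\,E_2\|+t_1\|E_3\|+|x_y(\cdot,0)|_\eps\big)\le C'+C\sqrt{t_1}\,\mathcal E .$$
Choose $t_1$ with $C\sqrt{t_1}\le1/2$, and let $\eps\to0$. By \eqref{Vest}, $V\in L^\infty_tH^\nu_y$. Then \eqref{grushin} gives $x_t\in L^\infty_tH^{\nu-2}_y$.

The equations \eqref{grushin} and \eqref{ode} express the $t$-derivatives of $V$ and $x_t$ by their $y$-derivatives of order at most two. Hence $V$, $x_t$ and $x_y$ are $C^{\nu'}$ up to $t=0$, where $\nu'\to\infty$ as $\nu\to\infty$. Since $s_y>0$, the same holds for $L,M,N$ in the coordinates $(s,t)$. As $\nu$ is arbitrary, the proof is complete.
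\end{proof}

\section{Regularity near Characteristic Boundary}\label{sec-char}

In this section, we treat a planar face.

\begin{theorem}\label{char}
Let $X$ be a closed convex $C^{1,1}$ surface which is isometric to $\hat g$ on $\{t\le t_*\}$ and smooth for $0<t<t_*$. Suppose $X(F)$ lies in a plane. Then $X|_{\{t\ge0\}}$ is smooth up to $\sigma$. Any two such surfaces are congruent near $\sigma$.
\end{theorem}

\begin{proof}
Let $z\ge0$ be the height over the plane. For small $t>0$,
\begin{equation}\label{height}
\nabla^2z=\sqrt{1-|\nabla z|^2}\,\II,\qquad \det\nabla^2z=K(1-|\nabla z|^2),\qquad 0\le z\le Ct^2 .
\end{equation}

{\it Step 1. Scaled estimates.} View $z$ as a convex function on the plane, so that $\det D^2z=K(1+|Dz|^2)^2$. Around a point with $t=\rho$, take a rectangle with sides $c\sqrt\rho$ parallel to the boundary and $c\rho$ normal to it. For small $c$, we have $t\approx\rho$ on it. Since $K$ is $C^{1,1}$ and vanishes on the boundary, its derivative along the long side is $O(\sqrt\rho)$. Map the rectangle to the unit square and divide $z$ by $\rho^2$. The result is a bounded convex function, whose Hessian determinant is uniformly Lipschitz and lies between two positive constants. In dimension two, such functions are strictly convex with a uniform modulus, and satisfy uniform interior $C^{2,\alpha}$-estimates; see \cite{Fi}. Therefore,
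$$L\le Ct,\qquad |M|\le C\sqrt t,\qquad C^{-1}\le N\le C .$$
By \eqref{hess} and \eqref{height}, the functions
$$z_\rho(x,y)=\rho^{-2}z(s_0+\sqrt\rho\,x,\rho y)$$
are then locally bounded in $C^{1,1}(\{y>0\})$ and solve locally uniformly elliptic equations. So they are locally bounded in $C^\infty$. Any limit $\bar z$, as $\rho\to0$ and $s_0$ converges, satisfies
\begin{equation}\label{limit}
(\bar z_{xx}+\kappa\bar z_y)\bar z_{yy}-\bar z_{xy}^2=K_t\,y,\qquad 0\le\bar z\le Cy^2,
\end{equation}
where $\kappa$ and $K_t$ are evaluated at the limit point on $\sigma$.

{\it Step 2. The leading term.} Put $\bar L=\bar z_{xx}+\kappa\bar z_y$, $\bar M=\bar z_{xy}$ and $\bar N=\bar z_{yy}$. Differentiating \eqref{limit} twice in $y$ yields
$$\bar N\bar N_{xx}-2\bar M\bar N_{xy}+\bar L\bar N_{yy}+(\kappa\bar N+2\bar L_y)\bar N_y-2\bar N_x^2=0 .$$
So $\bar N$ obeys the strong maximum principle. Let $N_0(s)=\sqrt{K_t(s,0)/\kappa(s)}$, and let $a$ be the upper limit of $z_{tt}/N_0$ as $t\to0$, taken over all $s$. Rescale at points realizing $a$. The limit has $\bar N\le aN_0$ everywhere, with equality at $(0,1)$. Hence $\bar N$ is constant and $\bar z=aN_0y^2/2$. Then \eqref{limit} forces $a=1$. The lower limit is treated in the same way. Thus every limit $\bar z$ equals $N_0y^2/2$.

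{\it Step 3. The full expansion.} The equation in \eqref{height} has a unique formal solution $N_0t^2/2+\sum_{i\ge3}z_i(s)t^i$. Indeed, its coefficient of $t^{i-1}$ is $i^2\kappa N_0z_i$ plus terms involving only earlier coefficients. Let $z'$ be a smooth function with this Taylor series, and $v=z-z'$. Let $L',M',N'$ be the components of $\nabla^2(z+z')/2$. Then
\begin{equation}\label{diff}
N'(e_1e_1v+kv_t)+L'v_{tt}-2M'(e_1v_t-ke_1v)+K\langle\nabla(z+z'),\nabla v\rangle=R,
\end{equation}
where $R$ is smooth and vanishes to infinite order on $\sigma$. By Step 2, the rescalings of this operator converge to $N_0\big(\partial_x^2+\kappa\,\partial_yy\partial_y\big)$.

We claim that $v=O(t^\nu)$ for every $\nu\ge2$. Otherwise, the maximum of $|v|/\big(t(t+\eps)^{\nu-1}\big)$ over a fixed strip, which exists since $v=O(t^2)$, tends to infinity as $\eps\to0$. It is attained at points with $t=\rho\to0$. Rescale $v$ at these points and divide by its value there. The rescaled $R$ tends to zero. So we obtain a limit $\bar v$ with
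$$\bar v_{xx}+\kappa(y\bar v_y)_y=0,\qquad \bar v(0,1)=1,\qquad |\bar v|\le y+y^\nu .$$
Put $y=|Y|^2/4$ with $Y\in\R^2$. Then $(y\bar v_y)_y=\Delta_Y\bar v$. After a scaling of $x$, $\bar v$ is harmonic in $\R^3$, the axis being removable. It has polynomial growth and is bounded in $x$, so it is a harmonic polynomial in $Y$ alone. Being radial and zero at $Y=0$, it vanishes. This contradiction proves the claim.

By the scaled Schauder estimates, all derivatives of $v$ also vanish to infinite order. So $z$, and hence $\II$ and $X$, are smooth up to $\sigma$.

{\it Step 4. Uniqueness.} Now let $z'$ be the height function of a second such surface. Then $v=z-z'$ is smooth, vanishes to infinite order on $\sigma$, and solves \eqref{diff} with $R=0$. Since $L'=\kappa N_0t+O(t^2)$, $M'=O(t)$ and $N'=N_0+O(t)$, the equation reads
$$\alpha_0(tv_{tt}+v_t)+\alpha_1v_{ss}+\alpha_2tv_{st}+\alpha_3tv_t+\alpha_4v_s=0,$$
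with smooth $\alpha_i$ and $\alpha_0,\alpha_1>0$. Put $t=|Y|^2/4$, so that $t\partial_t=\frac12Y\cdot\nabla_Y$. We get an elliptic equation in $(s,Y)$, with smooth coefficients near $Y=0$. Its solution $v$ vanishes to infinite order on $Y=0$. By Aronszajn's theorem \cite{Ar}, $v=0$ near $\sigma$. By \eqref{height}, the two second fundamental forms agree there.
\end{proof}

\section{Replacement near a Bent Face}\label{sec-replace}

In this section, we carry out the construction near one curve $\sigma$. For a closed convex surface $X$ parametrized by $S$, set
$$O(X)=\int_FmX\,dA,\qquad \beta(X)=\operatorname{dist}\big(O(X),X(S)\big).$$
The function $\beta$ is continuous. Since $m>0$ in the interior of $F$, we have $\beta(X)=0$ if and only if $X(F)$ lies in a supporting plane.

Given $t_0$ and $r$, let $\mathcal A=\{t_0/4\le t\le t_0/2\}$. Let $\mathcal H$ be the set of smooth symmetric tensors $h$ supported in $\mathcal A$ with $\|h\|_{C^4}\le r$, in the $C^\infty$-topology. Given also $b$ and a smoothing $\gamma$, a {\it configuration} is a pair $(X,\lambda)$ with the following properties: $X$ is an approximating surface, its metric on $\{t\le t_*\}$ is $\gamma+h$ with $h\in\mathcal H$, $\beta(X)\ge b$, and $\lambda\in\R^3$ has $|\lambda|\le b/2$.

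\begin{prop}\label{replace}
Let $b,\eps_0>0$. There exist $t_0,r\in(0,\eps_0)$ and a smoothing $\gamma$ with $\|\gamma-\hat g\|_{C^2}<\eps_0$, for which the following holds. All metrics $\gamma+h$, $h\in\mathcal H$, have $K>0$ and $\Delta K\ge-C_0-1$. For each $\tau\in(0,t_0/8)$, there is a continuous map $(X,\lambda)\mapsto(h',\lambda')$ on configurations, invariant under rigid motions of $X$, with $|\lambda'|\le b/2$ and $h'$ in a fixed compact subset of $\mathcal H$. Call $(X,\lambda)$ stationary if $(h',\lambda')=(h,\lambda)$. Then:

$\operatorname{(1)}$ If $(X,\lambda)$ is stationary, there is a smooth isometric immersion $Y$ of $(\{\tau\le t\le t_*\},g)$ with $Y=X$ for $t\ge t_0/2$.

$\operatorname{(2)}$ Let $(X_i,\lambda_i)$ be stationary for $\tau_i\to0$, with $X_i\to X$. A subsequence of the $Y_i$ converges to a smooth isometric immersion $Y$ of $\{0\le t\le t_*\}$ with $L>0$ on $\sigma$. It is injective on $\{0\le t\le2t_0\}$, and $|Y-X|\le t_0^2$.
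\end{prop}

\begin{proof}
Fix $t_0$ as required for \eqref{small}. We will choose, in this order, $r$, $\delta$, $\eta$ and $\|\gamma-\hat g\|_{C^2}$, each small in terms of the preceding ones. In Steps 1--4, all estimates are uniform in $\tau$, in the configuration, and in $\gamma$ near $\hat g$.

Fix a point $x_*$ on the circle $t=3t_0/4$. The frame $(e_1,e_2,\n)$ of $X$ at $x_*$ identifies the ambient space, and the fibre $E_{x_*}$, with $\R^3$. We put the origin at
$$O=O(X)+\lambda .$$
The Darboux function $u_X$ of $X$ has $b/2\le p\le d$ and a uniformly bounded Hessian.

{\it Step 1. Solutions in the disc.} On $(U,\gamma)$, the function $u_X$ is an $\eps$-approximate solution of \eqref{eq} with $\eps=C(\sqrt r+\sqrt\delta)$; take $A'=p\,\II$. On $\Gamma$ we have $L\ge K/C_1\ge ct_0$. So Lemma \ref{dirichlet} gives a solution $u_\delta$ equal to $u_X$ on $\Gamma$, and also a solution $u_0$ for $\delta=0$. By \eqref{grad} with $v_0=u_X$, both are $C^1$-close to $u_X$ when $r$ and $\delta$ are small. In particular, $P=p$ for both. By Lemma \ref{dirichlet}(1),
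\begin{equation}\label{close}
|u_\delta-u_0|\le C\sqrt\delta .
\end{equation}

{\it Step 2. The holonomy of $u_\delta$.} By \eqref{curv}, the connection of $u_\delta$ has curvature $\pm\delta m\,(\xi\times\cdot)\,dA$. Take a diffeomorphism of the unit disc onto $U$ sending $0$ to $x_*$, and trivialize $E$ by parallel transport along the rays. In this trivialization the connection form is $O(\delta)$, whatever the size of $\II$. By the Stokes formula, the holonomy along the circle $t=3t_0/4$, suitably oriented, is the rotation with vector
$$Z_\delta=\delta\int_Fm\,\xi\,dA+O(\delta^2).$$
Here $\xi:U\to\R^3$ has $|\xi|^2=-2u_\delta$ and induces the metric $\gamma+O(\delta)$. Hence $\xi/|\xi|$ induces a metric uniformly close to that induced by the embedding $(X-O)/|X-O|$. The surfaces $X$ form a precompact family in $C^1$. So (J) shows that $\xi$ is uniformly close to a rotation of $X-O$. Near $x_*$, $\xi$ is an isometric immersion with bounded $\II$, by (H), and it has the same differential as $X$ at $x_*$. So this rotation is close to the identity. Since $\int_Fm(X-O)\,dA=-\lambda$, we obtain
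\begin{equation}\label{hol}
|Z_\delta+\delta\lambda|\le\delta b/4,
\end{equation}
provided $r$, $\delta$ and $\|\gamma-\hat g\|_{C^2}$ are below a threshold depending only on $b$ and $t_0$. We now fix $r$ below this threshold, and small enough for the assertion on $\gamma+h$ and for Step 6.

{\it Step 3. The solution in the collar.} Consider \eqref{eq} on $U_\tau$ with the true metric $g$; note that $m=0$ there. Let $\eta>0$. If $\gamma$ is close enough to $\hat g$, then $u_\delta$ is an $\eta$-approximate solution. To see this, take for $A'$ the tensor $A(u_\delta)$ of the metric $\gamma$. The errors then involve only $\|\gamma-g\|_{C^2}$ and the gradient of $u_\delta$. By \eqref{tang} for $u_\delta$, Lemma \ref{dirichlet}(2) applies when $\eta$ is small. It gives a solution $u_1$ with the boundary values of
$$\underline u=u_\delta+\eta w ,$$
and $|u_1-u_\delta|\le C\eta$. By \eqref{grad}, $u_1$ is $C^1$-close to $u_X$. So $P=p$, and $u_1$ solves the Darboux equation of $g$. Also $u_1=u_X$ on $\Gamma$.

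{\it Step 4. The map.} On $\{t_0/8<t<t_0\}$, the functions $u_0$, $u_\delta$ and $u_1$ all solve the Darboux equation of $g$. By (H), they are locally bounded in $C^\infty$. By \eqref{close} and interpolation, $u_\delta-u_0\to0$ locally in $C^\infty$ as $\delta\to0$. Likewise, $u_1-u_\delta\to0$ as $\eta\to0$. Let $Z$ be the rotation vector of the holonomy of $u_1$. For $\eta$ small in terms of $\delta$, we have $|Z-Z_\delta|\le\delta b/4$. By \eqref{hol},
$$\lambda'=\lambda+Z/\delta\quad\text{satisfies}\quad|\lambda'|\le b/2 .$$

Develop $u_0$ into an isometric immersion $W$ of $(U,\gamma)$, and $u_1$ into an isometric immersion $Y$ of the universal cover of $(U_\tau,g)$. In both cases, start with the frame of $X$ at $x_*$ and use $O$ as the origin. If $\ell$ is the length of $\sigma$, then $Y(s+\ell,t)=e^{\mathcal Z}Y(s,t)$, where $\mathcal Z=\pm Z\times\cdot\,$. Thus $Y^\flat=e^{-s\mathcal Z/\ell}Y$ is single valued. Moreover, $Y^\flat-W\to0$ in $C^\infty(\mathcal A)$ as $\delta,\eta\to0$.

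Take a cutoff function $\chi(t)$, equal to $1$ for $t\le t_0/4$ and to $0$ for $t\ge t_0/2$, with $d\chi$ supported in the interior of $\mathcal A$. Take $\chi_1$ supported in $\mathcal A$ and equal to $1$ on the support of $d\chi$. Set
$$Y^*=\chi W+(1-\chi)Y^\flat,\qquad h'=\chi_1\,(dY^*\cdot dY^*-g).$$
For small $\delta$ and $\eta$, we have $\|h'\|_{C^4}\le r$, and all derivatives of $h'$ are uniformly bounded. This defines the map, and it is continuous. We fix $\delta$, $\eta$ and $\gamma$ accordingly.

Suppose $(X,\lambda)$ is stationary. Then $Z=0$, so $Y$ is single valued. Since $h'=h$, $Y^*$ is an isometric immersion of $(U,\gamma+h)$. Its Darboux function equals $u_0$ or $u_1$ outside $\mathcal A$, and is $C^2$-close to $u_0$ in $\mathcal A$. So it is admissible, has $P=p$, and equals $u_X$ on $\Gamma$. By Lemma \ref{dirichlet}(1) for the metric $\gamma+h$, it equals $u_X$ in $U$. Hence $Y^*$ and $X$ have the same fundamental forms, and the same position and frame at $x_*$. Thus $Y=Y^*=X$ for $t_0/2\le t\le t_0$. We extend $Y$ by $X$, and (1) follows.

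{\it Step 5. Estimates uniform in $\tau$.} Constants may now depend on all parameters except $\tau$. For stationary configurations, $h$ lies in a compact set. So $X|_U$, and hence $u_\delta$ and $\underline u$, are bounded in $C^\infty$. Write $u=u_1$ and $A=A(u)$, and let $\mathcal L=(\operatorname{cof}A)^{ij}\nabla_{ij}$. We have $\tr A\ge2p\sqrt K$ and $A(\underline u)\ge\eta g/2$. So there is a fixed small $t_1>0$ such that
$$\mathcal L(u-\underline u)\le2Kp^2-\frac\eta2\tr A\le-\frac\eta4\tr A\quad\text{for }\tau\le t\le t_1 .$$
For a fixed small $c>0$, the function $\Psi=u-\underline u+c(t-\tau)$ therefore satisfies $\mathcal L\Psi\le-\frac\eta8\tr A$. It vanishes on $t=\tau$ and has a positive lower bound on $t=t_1$, if $\tau<t_1/2$.

Next, differentiate $\det A=Kp^2$ in $s$. We have $|K_s|\le CK$ and $|\nabla p|\le C\tr A$. Commuting $\partial_s$ with $\nabla^2$ produces terms bounded by $C(\tr A+\det A)$. Hence $|\mathcal L\,\partial_s(u-\underline u)|\le C\tr A$. The maximum principle gives $|\partial_s(u-\underline u)|\le C\Psi$, so that $|u_{st}|\le C$ on $t=\tau$. On this circle, $M$ is thus bounded, and $L$ lies between two positive constants by \eqref{tang}. So $N=(K+M^2)/L$ is bounded there as well. By (G) and (H), $|\II|\le C$ on all of $U_\tau$.

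{\it Step 6. The limit.} By Step 5, a subsequence of the $Y_i$ converges to a $C^{1,1}$ isometric immersion $Y$ of $\{0\le t\le t_*\}$, smooth for $t>0$. Its Darboux function is smooth on $\sigma$, being a limit of the functions $\underline u(\cdot,\tau_i)$. By \eqref{tang}, $1+u_{ss}+\kappa u_t\ge\eta/2$ on $\sigma$. Theorem \ref{nonchar} shows that $Y$ is smooth up to $\sigma$, with $L>0$.

On $\{0\le t\le2t_0\}$, the metrics of $X$ and $Y$ are uniformly close, their Darboux functions are $C^1$-close, and $X=Y$ for $t\ge t_0/2$. Apply (J) to their radial projections, as in Step 2. It shows that $Y$ is injective there and $|Y-X|\le t_0^2$, provided $r$, $\delta$, $\eta$ and $\|\gamma-\hat g\|_{C^2}$ were chosen below a threshold depending only on $b$ and $t_0$.
\end{proof}

\section{Proof of the Main Theorems}\label{sec-proof}

In this section, we combine the constructions near all boundary curves. Theorem \ref{main} is a consequence of Theorem \ref{dich}.

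\begin{proof}[Proof of Theorem \ref{dich}]
Part (1) follows from Theorem \ref{char}. For part (2), we add the index $j$ to the objects associated with $\sigma_j$, and let
$$I=\{j:\ \beta_j(X_0)>0\}\ne\emptyset .$$
Choose $b>0$ with $\beta_j(X_0)>3b$ for $j\in I$. Take $\eps_0$ so small that every approximating surface whose metric is within $2\eps_0$ of $\hat g$ has $\beta_j\ge2b$ for $j\in I$.

For $j\in I$, apply Proposition \ref{replace} with $b_j=b$ and $\eps_0$, and keep these data fixed. For $j\notin I$, apply it with $b_j=1/i$ and $\min\{\eps_0,1/i\}$, where $i$ is a positive integer. Set
$$\mathcal K=\prod_{j=1}^J\mathcal H_j\times\{\lambda_j\in\R^3:\ |\lambda_j|\le b_j/2\}.$$
For $(h,\lambda)\in\mathcal K$, let $X_h$ be the convex embedding of the metric which equals $\gamma_j+h_j$ near each $F_j$ and $g$ elsewhere. Modulo rigid motions, it depends continuously on $h$, by (W) and the estimates of Section \ref{sec-convex}. Let $\vartheta:[0,\infty)\to[0,1]$ be continuous, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. For small $\tau>0$, define $\Phi:\mathcal K\to\mathcal K$ by
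$$\Phi_j(h,\lambda)=\vartheta\big(\beta_j(X_h)/b_j\big)\,(h_j',\lambda_j').$$
Here $(h'_j,\lambda'_j)$ is the image of $(X_h,\lambda_j)$ under the map of Proposition \ref{replace}, and $\Phi_j=0$ if $\beta_j(X_h)\le b_j$. The set $\mathcal K$ is closed and convex, and $\Phi$ is continuous with precompact image. By the Schauder-Tychonoff theorem, $\Phi$ has a fixed point. At any fixed point, $(X_h,\lambda_j)$ is stationary whenever $\beta_j(X_h)\ge2b_j$. This includes all $j\in I$.

{\it Claim.} For some $i$ and all small $\tau$, every fixed point has $\beta_j(X_h)\ge2b_j$ for all $j$.

Suppose not. Then there are $j_0\notin I$, a sequence $i\to\infty$, numbers $\tau_i\to0$, and fixed points with $\beta_{j_0}(X_h)<2/i$. After rigid motions, a subsequence of the surfaces $X_h$ converges to a closed convex $C^{1,1}$ surface $X$. Near $F_j$, for $j\notin I$, its metric is $\hat g$, and it is smooth for $t>0$ by (H). Moreover, $X(F_{j_0})$ is planar. Near $\sigma_j$, for $j\in I$, replace $X$ by the immersion of Proposition \ref{replace}(2). We obtain a smooth isometric immersion $Y$ of $D$, which is smooth up to $\sigma_j$ with $L>0$ for $j\in I$.

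The face $X_0(F_{j_0})$ is planar too. By Theorem \ref{char}, $Y$ and $X_0$ are congruent near $\sigma_{j_0}$. Two isometric immersions of a connected surface with $K>0$ which agree on an open set agree everywhere, by unique continuation; see \cite{GhS}. So $Y$ and $X_0$ are congruent on $D$. This contradicts Lemma \ref{chord} for $j\in I$, and the claim follows.

Fix such an $i$, take fixed points for a sequence $\tau\to0$, and let $X$ be a limit of the surfaces $X_h$. Proposition \ref{replace}(2) now applies at every $\sigma_j$. It gives a smooth isometric immersion $Y$ of $(\bar D,g)$, with $L>0$ on $\partial D$. Outside the collars $\{t\le t_{0,j}\}$ we have $Y=X$, and in the $j$-th collar $|Y-X|\le t_{0,j}^2$.

To see that $Y$ is an embedding, suppose $Y(x)=Y(x')$ with $x\ne x'$. Since $X$ is injective, we may assume that $x$ lies in the $j$-th collar. Recall that intrinsic and extrinsic distances on $X$ are uniformly comparable. So, for small $\eps_0$, the point $x'$ lies in no other collar, and $\operatorname{dist}(x,x')\le Ct_{0,j}^2<t_{0,j}$. Both points then lie in $\{t\le2t_{0,j}\}$, where $Y$ is injective. This is a contradiction.

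Finally, let $\eps_0\to0$. After rigid motions, $X\to X_0$, and hence $Y\to X_0$ uniformly on $\bar D$. By Lemma \ref{chord}, no $Y$ is congruent to $X_0|_{\bar D}$. Congruence classes are closed under uniform limits, so the embeddings $Y$ fall into infinitely many of them.
\end{proof}

\end{document}
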